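\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
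\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{\bf\Large Convergence of the renormalized porous medium equation\\ with white noise potential in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global-in-time convergence of the renormalized approximations of $\partial_tu=\Delta u^M+u\xi$, where $\xi$ is spatial white noise on $\T^2$, for $1<M<3/2$ and every continuous initial datum $u_0\ge0$. The limit does not depend on the regularization. At most countably many values of the finite part of the counterterm are excluded, and none if $M$ is close to one. The noise coefficient is linear, so it does not compensate the degeneracy, and there is no scale below which the noise is uniformly perturbative.

The main step is a strict comparison principle between different regularizations. It follows from a renormalized contraction estimate, an Aronson--B\'enilan inequality, and a percolation argument that finds above every point a range of heights at which the equation is linearly stable.

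\medskip\noindent\textbf{MSC 2020:} 60H17, 35K65, 35B51, 35R60.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the porous medium equation in a random potential,
\begin{equation}\label{eq:formal}
\partial_tu=\Delta u^M+u\,\xi\quad\text{on }(0,\infty)\times\T^2,\qquad u(0)=u_0\ge0,
\end{equation}
where $M>1$ and $\xi=\sum_{k\in(2\pi\Z)^2}\hat\xi_ke^{ik\cdot x}$ is spatial white noise. For $M=1$ this is the parabolic Anderson model. For $M>1$ it is both \emph{singular}, since $u\xi$ requires renormalization, and \emph{degenerate}, since the diffusivity $a(u)=Mu^{M-1}$ vanishes with $u$.

Tempelmayr and Weber \cite{TW25} obtained a priori regularity estimates for singular degenerate equations with noise $\sigma(u)\xi$. They assume that the noise is strongly damped at small heights: $|\sigma(u)|\lesssim|u|^N$ with $N\ge M+1$. The role of such a condition can be seen by scaling. At height $u$, the part of the noise below scale $\ell$ changes the solution by a relative amount of order $\ell\,u^{N-M}$. If $N\ge M$, this is small for small $\ell$, uniformly in bounded $u$. In \eqref{eq:formal} we have $N=1<M$, and it is small only if $\ell\ll a(u)$. So near the zero set of $u$ the noise is not a perturbation at any fixed scale. We show that the equation nevertheless has a renormalized solution for all times.

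\begin{assumption}[Regularization]\label{ass:m}
The multiplier $\m\colon\R^2\to[-1,1]$ is even, decays faster than every power, and satisfies $|\m(k)-1|\lesssim|k|$. We set
\[
\xi_\epsilon=\sum_k\m(\epsilon k)\hat\xi_ke^{ik\cdot x},\qquad C_\epsilon=\sum_{k\ne0}\frac{\m(\epsilon k)^2}{|k|^2}=\frac1{2\pi}\log\frac1\epsilon+O(1).
\]
\end{assumption}

For $c\in\R$, the renormalized equation is
\begin{equation}\label{eq:ren}
\partial_tu_\epsilon=\Delta u_\epsilon^M+u_\epsilon\xi_\epsilon-\frac{C_\epsilon+c}{M}\,u_\epsilon^{2-M},\qquad u_\epsilon(0)=u_0 .
\end{equation}
Let $M<2$, and let $\epsilon$ be so small that $C_\epsilon+c\ge0$. Then the counterterm is a monotone absorption, and the classical theory applies \cite{Vaz07}. For bounded $u_0\ge0$ there is a unique non-negative, locally in time bounded weak solution. If $u,u'$ solve \eqref{eq:ren} with bounded sources $f,f'$ added to the right hand side, then
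\begin{equation}\label{eq:L1}
\|(u-u')_+(t)\|_{L^1}\le e^{t\|\xi_\epsilon\|_\infty}\Big(\|(u-u')_+(0)\|_{L^1}+\int_0^t\|(f-f')_+\|_{L^1}\Big).
\end{equation}
We use \eqref{eq:L1} only for fixed $\epsilon$. Write $X_\infty=(-\Delta)^{-1}(\xi-\hat\xi_0)$. The main result is the following.

\begin{theorem}[Convergence]\label{thm:main}
Let $1<M<3/2$ and let $u_0\ge0$ be continuous. There is an at most countable set $\mathcal N\subset\R$ such that for $c\notin\mathcal N$ the following holds.
\begin{itemize}
\item[(i)] As $\epsilon\to0$, $u_\epsilon$ converges in probability in $C([0,T];L^k(\T^2))$ for all $T,k<\infty$. The limit $u$ does not depend on $\m$. It is unchanged if $u_0$ is replaced in \eqref{eq:ren} by non-negative data $u_{0,\epsilon}$ that converge uniformly to $u_0$.
\item[(ii)] Almost surely $u$ is bounded on bounded time intervals and $u(0)=u_0$. The pressure $p=\frac{M}{M-1}u^{M-1}$ is modelled on $X_\infty$ where it is positive: for every smooth $\phi$ with $X_\infty+\phi>0$,
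\[
(p-X_\infty-\phi)_+\in L^2(0,T;H^1(\T^2)).
\]
\end{itemize}
Moreover, there is a universal $M_0\in(1,3/2)$ such that $\mathcal N=\emptyset$ if $M\le M_0$.
\end{theorem}

For $M\le M_0$ the solution is thus defined for every $c$ and every continuous $u_0\geq0$. By (i) and a diagonal argument it depends continuously, in probability, on $u_0$.

We deduce Theorem~\ref{thm:main} from a pathwise statement. An \emph{approximating sequence} is a sequence $\xi_n$ of regularizations as in Assumption~\ref{ass:m}, at scales $\epsilon_n\in(2^{-n-1},2^{-n}]$, with multipliers from a finite set. For $\bb=(b_0,b_1)\in\R^2$, let $u_n(\bb)$ solve the corresponding equation \eqref{eq:ren} with $c=-b_0$ and with $\hat\xi_0$ replaced by $b_1$. By \eqref{eq:L1}, it is non-decreasing in $b_0$ and $b_1$. Let $\ee_0=(1,0)$ and $\ee_1=(0,1)$.

\begin{theorem}[Strict comparison]\label{thm:comp}
Let $1<M<3/2$. Let $i=0$, or let $i=1$ and $M\le M_0$. There is $\gamma_0>0$ such that for every approximating sequence the following holds almost surely. For all $T,H<\infty$ there is $N_0$ such that, for $n,n'\ge N\ge N_0$ and $\eta_N=2^{-\gamma_0N}$,
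\[
\sup_{t\le T}\big\|\big(u_n(\bb)-u_{n'}(\bb+\eta_N\ee_i)\big)_+(t)\big\|_{L^1}\le\eta_N ,
\]
simultaneously for all $|\bb|\le H$ and all initial data $0\le u_0\le H$.
\end{theorem}

\begin{remark}[Scope]
The restriction $M<3/2$ comes from the need for $r\geq1$ in \eqref{eq:exp}, which is essential in Step~3 of the proof of Proposition~\ref{prop:floor}. We do not treat $M\ge3/2$, we do not compute $M_0$, and we do not know whether $\mathcal N$ is empty for $M>M_0$. The solution is characterized as the limit of \eqref{eq:ren}, and we give no intrinsic formulation of the limit equation. Theorem~\ref{thm:main} does not contain the estimates of \cite{TW25}, which allow time-dependent noise, signed solutions and any dimension.
\end{remark}

\subsection{Strategy of the proof}

\noindent\textbf{Instabilities at all heights.} Freeze the diffusivity at a small value $a$. After rescaling, $a\Delta+\xi_\epsilon-C_\epsilon/a$ is $1/a$ times an Anderson Hamiltonian on a torus of size $1/a$, with an additional absorption $\frac1{2\pi}\log\frac1a$. The counterterm therefore stabilizes a typical region of size $a$. However, the top eigenvalue on a box of size $1/a$ grows like $\chi\log\frac1a$, where $\chi\approx0.171>\frac1{2\pi}$ is the best constant in Ladyzhenskaya's inequality \cite{CvZ21}. One should thus expect rare unstable spots at every height, with unbounded growth rates, and no Gronwall estimate. This heuristic is not used below, but it explains the form of Theorem~\ref{thm:comp}.

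\medskip\noindent\textbf{A margin.} To compare two equations we join them by a path and estimate the positive part of the derivative $\psi$ of the pressure along it. The shift $\eta\ee_i$, which we call the margin, contributes a negative source to the equation for $\psi$. An instability is linear in $\psi$, so this source beats it wherever $\psi_+$ is small enough. In this way we can change the regularization, provided the solution is kept above a floor whose height is a small power of $\epsilon$. The main task is to remove the floor.

\medskip\noindent\textbf{Windows of stable heights.} Moving the floor is not a small perturbation at nearby heights, so the margin cannot act there. But unstable spots are sparse, in space and in scale. This gives a slowly varying window of heights $[\delta(x),\rho(x)]$ that avoids all of them. Below the window we add an artificial absorption, and inside it the counterterm dominates the noise. Above it the perturbation has decayed by a power of $\delta/\rho$, and the margin takes over.

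\medskip\noindent\textbf{Renormalized contraction.} The decay is measured by $\int p^m\psi_+^q$, an infinitesimal form of the contraction functionals of \cite{CJM14}. Its strict dissipation replaces gradient bounds at the free boundary. We correct the weight $p^m$ so that the divergences cancel. One singular product survives this correction. It is controlled by an Aronson--B\'enilan inequality, which is available because the noise does not depend on time.

\medskip\noindent\textbf{Removing the margin.} Strict comparison gives convergence at the continuity points of a monotone function of the parameter. A shift in $b_1$ is a shift of the Gaussian variable $\hat\xi_0$, so for $i=1$ the exceptional parameters have probability zero.

\subsection{Examples}

\begin{example}[Regularizations]
For $\m=\mathbf 1_{|k|\le1}$ and $c=0$, the last term of \eqref{eq:ren} is $\sigma'\sigma\,C_\epsilon/a$ with $\sigma(u)=u$. This is the counterterm used in \cite{TW25} for white noise on $\T^2$. Convolution with a smooth, even, compactly supported probability density is also covered.
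\end{example}

\begin{example}[Vanishing data]
The datum $u_0$ may vanish on open sets, so the equation can be degenerate from the start. If $u_0=0$, the proof shows that $\mathcal N=\emptyset$ for all $M<3/2$. Hence solutions starting from any $u_{0,\epsilon}\to0$ tend to zero, however slowly the data converge.
\end{example}

\subsection{Related literature}

The case $M=1$ was solved in \cite{Hai14,GIP15}. Our subtraction of $X_\infty$ from the pressure is a nonlinear version of the transformation in \cite{HL15}. Quasilinear singular equations with non-degenerate diffusivity are treated in \cite{OW19,FG19,BDH19,GH19}. Global bounds for semilinear equations with nonlinear $\sigma$ are proved in \cite{CFW24,SZZ26,ES26}.

Degenerate equations have mostly been studied for noise that is white in time. See \cite{BDPR16,DGG19} for well-posedness, \cite{GSU26} for free boundaries, and \cite{DGG21} for martingale solutions with space-time white noise in one dimension. The closest work to ours is \cite{TW25}. The identity \eqref{eq:energy} below is a relative of the renormalized energy inequality there. We know of no earlier convergence result for \eqref{eq:formal} with $M>1$.

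Several ideas are borrowed. Chmaycem, Jazar and Monneau \cite{CJM14} found that $\int(u^\alpha-u'^\alpha)_+^q$ is non-increasing for the deterministic equation, for suitable $\alpha,q$ and $M<2$. Lemma~\ref{lem:AB} adapts the estimates of \cite{AB79,BC81}. The surface in Lemma~\ref{lem:window} is built as in Lipschitz percolation \cite{DDGHS10}. Discarding countably many values of a monotone parameter is familiar from front propagation \cite{BSS93}, and the shift of the mean of the disorder is in the spirit of \cite{AW90}.

\subsection{Notation}

Integrals without a domain are over $\T^2=\R^2/\Z^2$. The projection onto frequencies $|k|\le1/\ell$ is $\Pi_\ell$, and $\Delta^{-1}$ acts on the mean-free part. We set $\|f\|_{-1}=|\int f|+\|\nabla\Delta^{-1}f\|_\infty$, so that $|\int f\zeta|\le\|f\|_{-1}\|\zeta\|_{W^{1,1}}$. Expressions containing a power of $\psi_+$, even a negative one, are zero where $\psi\le0$.

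We fix an approximating sequence and $T,H$, and assume $|\bb|\le H$ and $0\le u_0\le H$. Constants $K$, and those implicit in $\lesssim$, may depend on $M,T,H$, the multipliers and the realization of $(\hat\xi_k)_{k\ne0}$. They do not depend on $n$, on the height $h$ introduced below, or on the smoothness of $u_0$. All statements of Sections~\ref{sec:red}--\ref{sec:main} hold almost surely for $n$ beyond a threshold with the same dependence.

\section{Reduction to non-degenerate equations}\label{sec:red}

\subsection{Pressure and floor}

Set $\theta=1/(M-1)>2$, $a=Mu^{M-1}$ and $p=\theta a$. Let $X_n=(-\Delta)^{-1}\xi_n$. Where it is positive, the pressure $p_n(\bb)$ of $u_n(\bb)$ satisfies
\begin{equation}\label{eq:P}
\partial_tp=a\,\Delta(p-X)+|\nabla p|^2-C+g,\qquad C=\E|\nabla X|^2,
\end{equation}
with $X=X_n$ and $g=b_0+b_1a$. We fix the exponents
\begin{equation}\label{eq:exp}
q=\min\{2,\tfrac\theta2\},\qquad j=\tfrac{q+1}2,\qquad m=\theta j-q,\qquad r=\tfrac mq,\qquad \mu=\tfrac m\theta .
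\end{equation}
Thus $r=\theta/2$ if $\theta\le4$, and $r=3\theta/4-1$ if $\theta\ge4$. In both cases $1<r<\theta-1$ and $\frac12\le\mu\le\frac32$.

Two more constants are chosen later. The first, $\kappa\in(0,\frac1{20})$, depends only on $q$ (Lemmas~\ref{lem:window} and~\ref{lem:noise}). The second, a large $K_0$, depends only on $\theta$ (Section~\ref{sec:change}). Put $h_n=2^{-\lceil n/K_0\rceil}$. The letter $h$ always denotes a dyadic number with $h\le h_{n-1}$, and
\[
L=\log\tfrac1h,\qquad \ell_1=h^{1+3\kappa},\qquad \ell_2=h^{1+10\kappa}.
\]
Then $\epsilon_n\ge h^{K_0}/4$, so that $C\lesssim L$.

By \eqref{eq:L1} it suffices to prove Theorem~\ref{thm:comp} for smooth positive $u_0$. Let $p_0$ be its pressure. We write $p_{n,h}(\bb)$ for the solution of \eqref{eq:P} with $X=X_n$ and
\begin{equation}\label{eq:floor}
g=b_0+b_1a+L^5(d/p)^r,\qquad p(0)^{1+r}=p_0^{1+r}+d^{1+r},
\end{equation}
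where $d=h^{1+\kappa}$. We call the new term in $g$ the floor. By Lemma~\ref{lem:barrier} below, $p_{n,h}$ is smooth, positive and bounded. In terms of $u$ the floor is a non-negative source proportional to $L^5d^rp^{\theta-1-r}$. Hence \eqref{eq:L1} gives
\begin{equation}\label{eq:hto0}
p_n(\bb)\le p_{n,h}(\bb),\qquad p_{n,h}(\bb)\to p_n(\bb)\ \text{ in }C([0,T];L^1)\text{ as }h\to0 .
\end{equation}
For pressures $p,p'$ of functions $u,u'$, we write $p\preceq_\eta p'$ if $\sup_{t\le T}\|(u-u')_+\|_{L^1}\le\eta$. Theorem~\ref{thm:comp} rests on two propositions, which are proved in Section~\ref{sec:paths}.

\begin{proposition}[Lowering the floor]\label{prop:floor}
There are $\gamma=\gamma(\theta)\in(0,1)$ and a universal $M_0>1$ such that, for $i$ as in Theorem~\ref{thm:comp} and $2h\le h_{n-1}$,
\[
p_{n,2h}(\bb)\preceq_h p_{n,h}(\bb+h^\gamma\ee_i).
\]
\end{proposition}

\begin{proposition}[Changing the regularization]\label{prop:change}
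For $i\in\{0,1\}$, $h=h_n$ and $\{n',n''\}=\{n,n+1\}$,
\[
p_{n',h}(\bb)\preceq_h p_{n'',h}(\bb+h\ee_i).
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:comp} (Strict comparison)}

We apply the propositions with $H+1$ in place of $H$. Iterating Proposition~\ref{prop:floor} over $h/2,h/4,\dots$ and using \eqref{eq:hto0} gives $p_{n,h}(\bb)\preceq_{h}p_n(\bb+Kh^\gamma\ee_i)$. For $\{n',n''\}=\{n,n+1\}$ we obtain
\[
p_{n'}(\bb)\le p_{n',h_n}(\bb)\preceq_{h_n}p_{n'',h_n}(\bb+h_n\ee_i)\preceq_{h_n}p_{n''}(\bb+Kh_n^\gamma\ee_i).
\]
Errors and margins add up along a chain of consecutive indices, and $\sum_{n\ge N}h_n^\gamma\lesssim2^{-\gamma N/K_0}$. By monotonicity in $\bb$, the theorem holds with $\gamma_0=\gamma/(2K_0)$. \qed

\section{Pointwise estimates}

We write
\[
\X=|\nabla X|^2-C,\qquad X_c=\Pi_{\ell_2}X,\qquad X_f=X-X_c,
\]
and $C_c=\E|\nabla X_c|^2$, $C_f=\E|\nabla X_f|^2$. Then $C=C_c+C_f$, and
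\begin{equation}\label{eq:Cc}
C_c\ge\tfrac1{2\pi}\log\min\{1/\ell_2,1/\epsilon_n\}-O(1).
\end{equation}
In particular $C_c\to\infty$ as $n\to\infty$, uniformly in $h$. The following standard bounds are proved in the appendix.

\begin{lemma}[Gaussian bounds]\label{lem:gauss}
\begin{itemize}
\item[(a)] For $X=X_n$ and $\ell\in\{\ell_1,\ell_2\}$,
\begin{gather*}
\|\nabla X\|_\infty+\|\nabla\Pi_\ell X\|_\infty\le L^2,\qquad \|X-\Pi_\ell X\|_\infty\le\ell L,\\
\|\Delta\Pi_\ell X\|_\infty\le L/\ell,\qquad\|\nabla^2\Pi_\ell X\|_\infty\le L/\epsilon_n .
\end{gather*}
\item[(b)] For $X=X_n$, $\ \|\nabla X_f\cdot\nabla X_c\|_{-1}+\||\nabla X_f|^2-C_f\|_{-1}\le\ell_2L^3$.
\item[(c)] Let $h=h_n$, $Y=X_{n+1}-X_n$, $X^s=X_n+sY$ and $\X^s=|\nabla X^s|^2-\E|\nabla X^s|^2$. Then $\|Y\|_\infty+\|\partial_s\X^s\|_{-1}\le\epsilon_nL^3$ for $s\in[0,1]$.
\item[(d)] $\|X^s\|_{C^{9/10}}+\|\X^s\|_{C^{-1/10}}\lesssim1$, and $X_n\to X_\infty$ uniformly.
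\end{itemize}
\end{lemma}

All equations that we shall use belong to one class.

\begin{definition}
Equation \eqref{eq:P} is \emph{admissible} if the following holds. Either $X=X_n$, or $X=X^s$ and $h=h_n$. The function $g=g(x,p)$ is
\[
g=b_0+b_1a+L^5(d/p)^r-L^5\varsigma,\qquad |b_0|,|b_1|\le H+1.
\]
Here $d=d(x)$ is smooth, $h^{1+\kappa}\le d\le h$ and $|\Delta d|\le L/h$. Either $\varsigma=0$, or $\varsigma=(1+(p/\delta)^r)^{-1}$ for a smooth function $\delta(x)>0$. The initial datum is smooth and $d\le p(0)\lesssim1$.
\end{definition}

\begin{lemma}[Barriers]\label{lem:barrier}
An admissible equation has a smooth solution on $[0,T]$, and
\[
4L\ell_1\le p\lesssim1,\qquad |g|+p\,|\partial_pg|\le h^{-4\kappa}.
\]
\end{lemma}

\begin{proof}
Between positive barriers the equation is uniformly parabolic, and it has divergence form in the variable $u$. By \cite[Chapter V]{LSU68} it suffices to construct the barriers.

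\textbf{Step 1} (upper bound). For small $\iota\in\R$ consider
\[
Z=\theta\iota(-\Delta)^{-1}\mathcal R,\qquad \mathcal R=\frac{\X+2\nabla X\cdot\nabla Z+|\nabla Z|^2}{1+\iota(X+Z)} .
\]
Multiplication is continuous from $C^{9/10}\times C^{-1/10}$ to $C^{-1/10}$. So by Lemma~\ref{lem:gauss}(d) this is a contraction on the unit ball of $C^{19/10}$, for $|\iota|\le1/K$. The fixed point $Z_\iota$ satisfies $\|\partial_\iota Z_\iota\|_\infty\lesssim1$, and it is smooth by elliptic regularity. For large $P$, the function $\bar p=P+X+Z_{1/P}$ satisfies $\partial_P\bar p\ge\frac12$ and
\[
\frac{\bar p}{\theta}\Delta(\bar p-X)+|\nabla\bar p|^2-C=\frac{\bar p}P\int\mathcal R\lesssim1 .
\]
Also $g(\bar p)\lesssim P$. Thus $P(t)=Ke^{Kt}$ gives a supersolution that lies above $p(0)$.

\textbf{Step 2} (lower bound). Let $\vartheta=h^{3\kappa/(1+r)}$, so that $\vartheta^{1+r}h=\ell_1$. Put $\underline p=\vartheta d+X-\Pi_{\ell_1}X$. Since $r\geq1$ we have $\vartheta d\ge h^{1+5\kappa/2}$. Hence $\frac12\vartheta d\le\underline p\le2\vartheta d\le p(0)$. By Lemma~\ref{lem:gauss}(a),
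\[
\frac{\underline p}\theta\,|\Delta(\underline p-X)|\le2\vartheta h\Big(\frac Lh+\frac L{\ell_1}\Big)\le4L\vartheta^{-r},\qquad g(\underline p)-C\ge2^{-r}L^5\vartheta^{-r}-2L^5 .
\]
As $\vartheta^{-r}\ge h^{-3\kappa/2}$, the function $\underline p$ is a stationary subsolution. So $p\ge\frac12\vartheta d\ge4L\ell_1$ and $(d/p)^r\le2^rh^{-3\kappa}$. The bound on $g$ follows.
\end{proof}

From now on $p$ solves an admissible equation, and
\[
v=p-X,\qquad \cL=\partial_t-a\Delta-2\nabla p\cdot\nabla,\qquad V=\tfrac1\theta\Delta v+\partial_pg .
\]
The linearization of \eqref{eq:P} at $p$ is $\cL-V$. Set $\Lambda=h^{-1-8\kappa}$ and $\lambda_\ell(t)=\min\{1/t,\ell^{-3}\}$. The next lemma shows that $\nabla Y\cdot\nabla v$ is weakly small as soon as $Y$ is small.

\begin{lemma}[Aronson--B\'enilan inequality]\label{lem:AB}
We have $\partial_tp\ge-2(\Lambda+2/t)\,p$. Moreover, let $Y$ be smooth with $\|Y\|_\infty\le\ell\le h$ and $\|\nabla Y\|_\infty\le2L^2$. Then for $0\le\zeta\in W^{1,1}(\T^2)$,
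\begin{equation}\label{eq:compens}
\Big|\int\zeta\,\nabla Y\cdot\nabla v\Big|\lesssim\ell\int\Big[|\nabla\zeta||\nabla v|+\zeta\Big(\frac{|\nabla p|^2}p+\Lambda+\lambda_\ell(t)\Big)\Big].
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1} (time derivative). Let $\lambda=\Lambda+2/t$, $X'=X-\Pi_{\ell_1}X$ and $\Theta=p-X'+2L\ell_1$. Then $p+L\ell_1\le\Theta\le2p$. Since $X$ and $g$ do not depend on time, $\pi=\partial_tp$ solves $\cL\pi=V\pi$. By \eqref{eq:P},
\begin{align*}
\cL\pi&=\frac\pi p\big(\pi-|\nabla p|^2+C-g+p\,\partial_pg\big),\\
\cL\Theta&=-a\Delta\Pi_{\ell_1}X-|\nabla p|^2+2\nabla p\cdot\nabla X'-C+g .
\end{align*}
The function $W=\pi+\lambda\Theta$ is positive for small $t$. At a first zero of $W$ we would have $\cL W\le0$ and $\pi=-\lambda\Theta$. Using $|\dot\lambda|\le\lambda^2/2$ and Lemmas~\ref{lem:gauss}(a) and~\ref{lem:barrier}, at that point
\begin{align*}
\frac{\cL W}\lambda&\ge\frac{\lambda\Theta}2+\frac{L\ell_1}p|\nabla p|^2-2L^2|\nabla p|-\frac{Lp}{\ell_1}-Kh^{-4\kappa}\\
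&\ge\frac{\Lambda p}2-\frac{2L^3p}{\ell_1}-Kh^{-4\kappa}>0 .
\end{align*}
Hence $W>0$, which gives the first claim.

\textbf{Step 2} (compensation). By \eqref{eq:P} and Step~1, $\Delta v\ge-R$ with $R=\theta|\nabla p|^2/p+K(\Lambda+1/t)$. So $|\Delta v|\le\Delta v+2R$, and
\[
\int\zeta|\Delta v|\le\int|\nabla\zeta||\nabla v|+2\int\zeta R .
\]
For $t\ge\ell^3$, \eqref{eq:compens} now follows from $\int\zeta\nabla Y\cdot\nabla v=-\int Y(\nabla\zeta\cdot\nabla v+\zeta\Delta v)$. For $t\le\ell^3$ use instead $|\nabla Y||\nabla v|\le2L^2(|\nabla p|+L^2)\le\ell(|\nabla p|^2/p+\ell^{-3})$.
\end{proof}

\section{Stability of the linearized equation}

\subsection{Renormalized contraction}

Let $\psi$ be a smooth solution of
\begin{equation}\label{eq:lin}
\cL\psi=V\psi+S ,
\end{equation}
and let $\omega=\omega(x)$ be positive and Lipschitz. We remove the fine part of the noise from the pressure by setting $z=p-X_f$ and $\bar a=z/\theta$. Define
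\[
\bar G=\omega z^m\psi_+^q,\qquad G=(p/z)^{2\theta-1}\bar G,\qquad \A=q\frac{\nabla\psi}\psi,\qquad \B=\frac{\nabla z}{\bar a},
\]
\[
\cD=\int\bar G\Big(\bar a|\A|^2+\bar a|\B|^2+\frac{C_c}{\bar a}\Big),\qquad \cW=\int\bar G\,\bar a\,|\nabla\log\omega|^2 .
\]
By Lemmas~\ref{lem:gauss} and~\ref{lem:barrier}, the ratio $e=X_f/z=p/z-1$ satisfies $|e|\le h^{7\kappa}$. So $G$, $\bar G$ and $\omega p^m\psi_+^q$ agree up to a factor $2$. Note that
\begin{equation}\label{eq:gradG}
\nabla\bar G=\bar G(\A+\mu\B+\nabla\log\omega).
\end{equation}
Finiteness of $\cD$, and the integration by parts that produces $\psi_+^{q-2}|\nabla\psi|^2$, follow by approximating $\psi_+^{q-2}$ monotonically by bounded functions.

\begin{proposition}\label{prop:energy}
Let $X=X_n$ and $\lambda=\lambda_{\ell_2L}$. Then
\begin{equation}\label{eq:master}
\begin{aligned}
\frac d{dt}\int G\le{}&-\frac{q-1}{32}\cD+K\cW+h^\kappa\lambda(t)\int G\\
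&+\int\Big[j\,\nabla\bar G\cdot\nabla X_c+(mg+qp\,\partial_pg)\frac Gp+qS\frac G\psi\Big].
\end{aligned}
\end{equation}
For every admissible equation, \eqref{eq:master} also holds with $(X_c,X_f,C_c,\lambda)$ replaced by $(X,0,C,0)$ throughout.
\end{proposition}

\begin{proof}
\textbf{Step 1} (an identity). Let $k_0=m+1-2\theta$ and $\Omega=p^{2\theta-1}z^{k_0}$, so that $G=\omega\Omega\psi_+^q$. This weight is chosen so that $\nabla X_f$ drops out of the drift:
\[
2\nabla p-a\nabla\log(a\Omega)=-\frac{k_0}\theta a\B,\qquad \partial_t\log\Omega=(m+k_0e)\frac{\partial_tp}p .
\]
We insert \eqref{eq:P} and \eqref{eq:lin} and integrate the term $\Delta\psi$ by parts. Since $m+q=\theta j$,
\begin{equation}\label{eq:identity}
\begin{aligned}
\frac d{dt}\int G={}&\int G\Big[\Big(j+\frac{k_0e}\theta\Big)\Delta v+(m+k_0e)\frac{|\nabla p|^2-C+g}p+q\,\partial_pg+\frac{qS}\psi\Big]\\
&-\int Ga\Big[\frac{q-1}q|\A|^2+\frac{k_0}\theta\A\cdot\B+\A\cdot\nabla\log\omega\Big].
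\end{aligned}
\end{equation}

\textbf{Step 2} (negligible terms). Call a term negligible if it is bounded by $o(h^\kappa)(\cD+\cW+\lambda\int G)$, and write $\simeq$ for equality up to such terms. Put
\[
\mathcal Z=G\big(|\A|+|\B|+|\nabla\log\omega|+L^2/\bar a\big).
\]
Then $|\nabla G|+|\nabla\bar G|+p|\nabla(G/p)|\lesssim\mathcal Z$. Moreover $|\nabla v|+|\nabla p|\lesssim\bar a|\B|+L^2$, so
\begin{equation}\label{eq:Z}
\int\mathcal Z(1+|\nabla v|)+\int\frac Gp\big(|\nabla p|^2+C\big)\lesssim L^4(\cD+\cW).
\end{equation}
Multiplying an integrand of \eqref{eq:Z}, $\cD$ or $\cW$ by $O(e)$ therefore gives a negligible term. The same is true for $Gg/p$, because $|eg|\le h^{3\kappa}$. Furthermore,
\begin{equation}\label{eq:three}
\int\frac Gp\nabla X_f\cdot\nabla v\simeq0,\qquad\int\frac Gp\nabla X_f\cdot\nabla X_c\simeq0,\qquad\int\frac Gp\big(|\nabla X_f|^2-C_f\big)\simeq0 .
\end{equation}
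For the first, use \eqref{eq:compens} with $\zeta=G/p$ and $\ell=\ell_2L$. For the others, use Lemma~\ref{lem:gauss}(b). In each case conclude with \eqref{eq:Z} and the bounds $\ell_2L^3/p\le h^{7\kappa}L^2$ and $\ell_2L\Lambda=h^{2\kappa}L$.

\textbf{Step 3} (cancellation of the divergences). We have $\nabla e=\nabla X_f/z-e\B/\theta$, and hence
\[
\nabla G=\nabla\bar G+(2\theta-1)\frac Gp\nabla X_f+O(e)\mathcal Z,\qquad \nabla(eG)=\frac Gp\nabla X_f+O(e)\mathcal Z .
\]
Integrating by parts, and using \eqref{eq:three} and $\nabla v=\bar a\B-\nabla X_c$, gives
\[
\int eG\Delta v\simeq0,\qquad \int G\Delta v\simeq-\int\bar a\,\nabla\bar G\cdot\B+\int\nabla\bar G\cdot\nabla X_c .
\]
Next,
\[
|\nabla p|^2-C=\bar a^2|\B|^2-C_c+2\nabla X_f\cdot(\nabla v+\nabla X_c)+|\nabla X_f|^2-C_f .
\]
So by \eqref{eq:three},
\[
m\int G\,\frac{|\nabla p|^2-C}p\simeq\mu\int\bar G\Big(\bar a|\B|^2-\frac{C_c}{\bar a}\Big).
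\]

\textbf{Step 4} (dissipation). Insert these relations and \eqref{eq:gradG} into \eqref{eq:identity}. Up to negligible terms we obtain the second line of \eqref{eq:master} plus
\[
-\int\bar G\Big[\bar a\,\mathcal Q+\mu\frac{C_c}{\bar a}+\bar a\,(\A+j\B)\cdot\nabla\log\omega\Big],
\]
where, by \eqref{eq:exp},
\begin{align*}
\mathcal Q&=\frac{q-1}q|\A|^2+\Big(j+\mu+\frac1\theta-2\Big)\A\cdot\B+\mu(j-1)|\B|^2\\
&=(q-1)\Big[\frac1q\Big|\A+\frac q2\Big(1-\frac1\theta\Big)\B\Big|^2+\frac14\Big(1-\frac q{\theta^2}\Big)|\B|^2\Big].
\end{align*}
Since $q\le2$ and $q/\theta^2\le\frac14$, we have $\mathcal Q\ge\frac{q-1}{16}(|\A|^2+|\B|^2)$. Young's inequality now gives \eqref{eq:master}. If $X_f=0$, then $e=0$ and every $\simeq$ is an equality.
\end{proof}

\subsection{Windows of stable heights}

In this subsection $X=X_n$. A \emph{disc of size $\ell$} is a ball $D=B(y,2\ell)$, where $\ell\le\frac18$ is dyadic and $y\in\ell\Z^2$. Given $\eta_0\in(0,1)$, we call $D$ \emph{good} if
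\[
\osc(D):=\inf_{\mathbf k\in\R^2}\Big(\frac1{|D|}\int_D|\nabla X_c-\mathbf k|^4\Big)^{1/4}\le\eta_0\sqrt{C_c},
\]
and \emph{bad} otherwise.

\begin{lemma}[Windows]\label{lem:window}
There are $\kappa\in(0,\frac1{20})$ and $\beta_*>0$, depending only on $\eta_0$, with the following property. For every $h$ there is a smooth $\beta\colon\T^2\to[\beta_*,\kappa]$ such that
\[
\delta=h^{1+\beta},\qquad\rho=h^{1+\beta/10}
\]
satisfy $|\nabla\log\delta|\le h^{-1}$ and $|\nabla^2\log\delta|\le h^{-2}$, and every disc that contains a point $x$ and has size in $[\delta(x)/L,\rho(x)]$ is good.
\end{lemma}

\begin{proof}
Only discs of size in $[h^{1+\kappa},h]$ are considered in this proof. If $h<\epsilon_n^2$, they are all good, because $\osc(D)\lesssim hL/\epsilon_n\le h^{1/2}L$ by Lemma~\ref{lem:gauss}(a). We then take $\beta=\kappa/2$. So let $h\ge\epsilon_n^2$, in which case $C_c\ge L/20$ by \eqref{eq:Cc}. Below, $K_1,K_2,c_1$ are universal constants.

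\textbf{Step 1} (almost orthogonality). Let $n_0$ be a large integer. Call two discs \emph{separated} if they are disjoint or if the ratio of their sizes is at most $n_0^{-3}$. Let $D_1,\dots,D_{n_0}$ be pairwise separated. We claim that the seminorm $\Xi=\sum_k\osc(D_k)$ is $K_1\sqrt{n_0}$-Lipschitz as a function of $\xi\in L^2$.

For $\xi\in L^2$, the function $f=|\nabla^2X_c|$ satisfies $\|f\|_{L^2}\le\|\xi\|_{L^2}$, because $|\m|\le1$. Let $E_k$ be the union of those $D_l$ whose size is at most $n_0^{-3}$ times that of $D_k$. The sets $D_k\setminus E_k$ are disjoint, and $|E_k|\le n_0^{-5}|D_k|$. By the Sobolev--Poincar\'e and H\"older inequalities,
\[
\osc(D_k)\le K_2|D_k|^{-1/4}\|f\|_{L^{4/3}(D_k)}\le K_2\big(\|f\|_{L^2(D_k\setminus E_k)}+n_0^{-1}\|f\|_{L^2}\big).
\]
Summing over $k$ proves the claim.

\textbf{Step 2} (sparsity). For $x,x'$ in a disc,
\[
\E|\nabla X_c(x)-\nabla X_c(x')|^2\le\sum_{0<|k|\le1/\ell_2}\frac{\min\{4,16h^2|k|^2\}}{|k|^2}\le K_2(1+10\kappa L).
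\]
So $\E\osc(D)\le\frac12\eta_0\sqrt{C_c}$ if $\kappa/\eta_0^2$ is below a universal constant. By Gaussian concentration for Lipschitz functions \cite{Led01},
\[
\mathbb P(D_1,\dots,D_{n_0}\text{ are all bad})\le\exp\Big(-\frac{n_0\eta_0^2C_c}{8K_1^2}\Big)\le h^{c_1\eta_0^2n_0}.
\]
There are $O(h^{-2-4\kappa n_0})$ tuples of discs that lie in a common ball of radius $h^{1-\kappa}$. Fix $\kappa\le c_1\eta_0^2/8$ as above, and then $n_0\ge8/(c_1\eta_0^2)$. With probability at least $1-h$,
\begin{equation}\label{eq:sparse}
\text{no ball of radius $h^{1-\kappa}$ contains $n_0$ pairwise separated bad discs.}
\end{equation}
Since $\sum_n\sum_{h\le h_{n-1}}h<\infty$, the Borel--Cantelli lemma gives \eqref{eq:sparse} for all large $n$ and all $h$.

\textbf{Step 3} (a Lipschitz surface). Put $R=h^{1-\kappa/2}$, $\beta_y=\kappa10^{-y}$ and $I_y=[h^{1+\beta_{y-2}},h^{1+\beta_{y+2}}]$. Fix $x_0\in\T^2$. By \eqref{eq:sparse}, one of the $n_0$ annuli
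\[
\{3kR\le|x-x_0|\le(3k+1)R\},\qquad 1\le k\le n_0,
\]
meets no bad disc. Again by \eqref{eq:sparse}, there is $l\in\{1,\dots,n_0\}$ such that no bad disc with size in $I_{5l}$ meets $B(x_0,(3n_0+1)R)$. Let $y_{x_0}$ equal $5l$ in the region enclosed by the chosen annulus, equal $5n_0+1$ outside, and interpolate linearly in $|x-x_0|$ across it.

Let $y=\min_{x_0}y_{x_0}$, where $x_0$ runs through a finite $R$-net. Then $5\le y\le5n_0$, and $y$ is $5n_0/R$-Lipschitz. At each $x$ the minimum is attained by some $x_0$ for which $x$ lies in the annulus or is enclosed by it. In both cases, every disc containing $x$ with size in $I_{y(x)}$ is good.

Finally, let $\tilde y$ be a mollification of $y$ at scale $h$, and put $\beta=\beta_{\tilde y}$ and $\beta_*=\beta_{5n_0}$. Then $|\tilde y-y|\le\frac12$, so $[\delta/L,\rho]\subset I_y$. Also $|\nabla\log\delta|\lesssim L/R$ and $|\nabla^2\log\delta|\lesssim L/(Rh)$, which gives the derivative bounds.
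\end{proof}

\begin{lemma}[Noise term]\label{lem:noise}
If $\eta_0/(q-1)$ is a small enough universal constant, then
\[
j\int\nabla\bar G\cdot\nabla X_c\le\frac{q-1}{64}\cD+\cW+KL^4\int_{\{p\notin[\delta,\rho]\}}\frac Gp .
\]
\end{lemma}

\begin{proof}
For each size $\ell$, take smooth $\chi_D$ supported in $D$, with $\sum_D\chi_D^2=1$ and $|\nabla\chi_D|\le K_1/\ell$. Take a smooth $\chi$ supported in $[\frac12,2]$ with $\sum_{k\in\Z}\chi(2^k\cdot)^2=1$ on $(0,\infty)$. For a disc $D$ of size $\ell$ put
\[
a_D=\ell\sqrt{C_c},\qquad w_D=\bar G^{1/2}\chi_D\,\chi(a_D/\bar a).
\]
As $\bar a\lesssim1$ and $C_c\to\infty$, only sizes $\ell\le\frac18$ occur, and $\sum_Dw_D^2=\bar G$. On the support of $w_D$ we have $a_D/\bar a\in[\frac12,2]$. Using \eqref{eq:gradG}, $\mu\le\frac32$ and $\nabla\log\bar a=\B/\theta$, we get
\[
\sum_Da_D\int|\nabla w_D|^2\le K_1(\cD+\cW)
\]
with a universal $K_1$.

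In $\int\nabla(w_D^2)\cdot\nabla X_c$ we may subtract any constant vector from $\nabla X_c$. For a good disc, H\"older's inequality and $\|w_D\|_{L^4}\le K_2\ell^{1/2}\|\nabla w_D\|_{L^2}$ therefore give
\[
\Big|\int\nabla(w_D^2)\cdot\nabla X_c\Big|\le K_3\eta_0\,a_D\int|\nabla w_D|^2,
\]
with $K_2,K_3$ universal. For a bad disc we use $|\nabla X_c|\le L^2$ to obtain
\[
\Big|\int\nabla(w_D^2)\cdot\nabla X_c\Big|\le\eta_0\,a_D\int|\nabla w_D|^2+\frac{L^4}{\eta_0a_D}\int w_D^2 .
\]
If $w_D(x)\ne0$ and $p(x)\in[\delta(x),\rho(x)]$, then $\ell\in[\delta(x)/L,\rho(x)]$, because $1\ll\sqrt{C_c}\lesssim\sqrt L$. So $D$ is good by Lemma~\ref{lem:window}. Summing over $D$ finishes the proof.
\end{proof}

We fix $\eta_0$ accordingly. Then $\kappa$ and $\beta_*$ depend only on $q$. In particular, they are universal for $\theta\ge4$.

\section{Comparison along paths of equations}\label{sec:paths}

In both proofs we use a family $p^s$, $s\in[0,1]$, of solutions of admissible equations. The coefficients and data are smooth in $s$, and the equations are uniformly parabolic, so $p^s$ is smooth in $(s,t,x)$. We bound $(\partial_sp^s)_+$ for each fixed $s$, and suppress $s$ from the notation.

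Put $F=(\bar Gz)^{1/2}$. By \eqref{eq:gradG}, $\int|\nabla F|^2\lesssim\cD+\cW$. For a square $Q$ of side $\ell$ and $E\subset Q$, the inequalities of H\"older and Sobolev give
\begin{equation}\label{eq:sob}
\int_EF^2\lesssim\ell\,|E|^{1/2}\int_Q\big(|\nabla F|^2+\ell^{-2}F^2\big).
\end{equation}

\subsection{Proof of Proposition \ref{prop:floor} (Lowering the floor)}

Take $\delta,\rho$ from Lemma~\ref{lem:window}, and let $\gamma=\beta_*/5$ and $\eta=h^\gamma$. Choose $M_0$ so that $M\le M_0$ implies $\theta\ge4$ and $r\beta_*>10$. This is possible because, for $\theta\ge4$, $\beta_*$ is universal and $r=3\theta/4-1$.

\textbf{Step 1} (the path). Let $X=X_n$, $\varsigma=(1+(p/\delta)^r)^{-1}$, and define $d$ and $g$ by
\[
d^r=(1-s)h^{(1+\kappa)r}+s(8\delta)^r,\qquad g=b_0+b_1a+(1-s)\eta a^i+L^5(d/p)^r-L^5\varsigma .
\]
Take the initial datum from \eqref{eq:floor} with this $d$. The equation is admissible, since $h^{1+\kappa}\le d\le8\delta\le h$ and $|\Delta d|\lesssim d/h^2$.

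Because $\varsigma\ge0$, the comparison principle gives $p^0\le p_{n,h}(\bb+\eta\ee_i)$. For $s=1$ we have $\varsigma\le(\delta/p)^r$, and so
\[
(d/p)^r-\varsigma\ge(4\delta/p)^r\ge\big((2h)^{1+\kappa}/p\big)^r .
\]
Also $d\ge(2h)^{1+\kappa}$, so $p^1\ge p_{n,2h}(\bb)$. It remains to prove $p^1\preceq_hp^0$.

The derivative $\psi=\partial_sp$ solves \eqref{eq:lin}, with
\begin{equation}\label{eq:source}
S\le8^rL^5(\delta/p)^r-\eta a^i,\qquad \delta^{-r}p^r\psi\big|_{t=0}\lesssim h .
\end{equation}
Since $m=qr$, the floor does not contribute to $mg+qp\,\partial_pg$. A direct computation gives
\begin{equation}\label{eq:sink}
mg+qp\,\partial_pg\le K-mL^5\varsigma^2 .
\end{equation}

\textbf{Step 2} (local energies). For $y\in\T^2$ take $\omega=\delta^{-m}\exp(-\dist(\cdot,y)/h)$, so that $|\nabla\log\omega|\lesssim1/h$. Put
\[
J_y=\int G,\qquad \cB=\int_{\{p>\rho\}}\frac{Gp}{\rho^2},\qquad \mathcal M=\eta\int\frac{Gp^i}\psi .
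\]
Note that $G$ is comparable to $\exp(-\dist(\cdot,y)/h)\,(\delta^{-r}p^r\psi_+)^q$.

We combine Proposition~\ref{prop:energy} with Lemma~\ref{lem:noise}. On $\{p<\delta\}$ we have $\varsigma\ge\frac12$, so \eqref{eq:sink} absorbs the last term of Lemma~\ref{lem:noise} there. On $\{p>\rho\}$ that term is $\lesssim L^4\cB$. Splitting at $p=\rho$ and using $\rho\le h$,
\begin{equation}\label{eq:lower}
\cW+\frac{J_y}h+\int\frac Gp+\int\frac{Gp}{h^2}\lesssim\frac{\cD}{C_c}+\cB .
\end{equation}
By Young's inequality, the first term of $S$ in \eqref{eq:source} contributes at most
\[
KL^5\int\exp(-\dist(\cdot,y)/h)\,(\delta^{-r}p^r\psi_+)^{q-1}\le\frac{J_y}h+KL^{10}h^{q+1}.
\]
As $C_c\to\infty$, we arrive at
\begin{equation}\label{eq:ode}
\dot J_y\le\Big(h^\kappa\lambda-\frac1h\Big)J_y+KL^{10}h^{q+1}+\Big[KL^4\cB-\frac{q-1}{128}\cD-\frac1\theta\mathcal M\Big].
\end{equation}

\textbf{Step 3} (the margin absorbs the instabilities). Let $J_*=L^{11}h^{q+2}$. We show that the bracket in \eqref{eq:ode} is non-positive at every time at which $\max_yJ_y\le J_*$. Let
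\[
E=\big\{p>\rho,\ \psi>L^{-5}\eta\rho^2p^{i-1}\big\}.
\]
The part of $\cB$ coming from the complement of $E$ is at most $L^{-5}\mathcal M$.

Tile $\T^2$ by squares $Q$ of side $h$. On each of them $\delta$ and $\rho$ vary by a bounded factor, and we evaluate them at the centre. Since $r+i\ge1$, on $E$ we have
\[
\delta^{-r}p^r\psi\ge L^{-5}\eta\,(\rho/\delta)^r\rho^{1+i}.
\]
Chebyshev's inequality for $J_y$, with $y$ the centre of $Q$, therefore yields
\[
\frac{h^2|E\cap Q|}{\rho^4}\lesssim L^{21}\Big(\frac h\rho\Big)^{4+q}\Big(\frac{(\delta/\rho)^r}{\eta\rho^i}\Big)^q\le L^{21}\big(h^{-\beta/2+9r\beta/10-\gamma-2i}\big)^q .
\]
Here we used $h/\rho=h^{-\beta/10}$, $\delta/\rho=h^{9\beta/10}$, $\rho\ge h^2$ and $4+q\le5q$. The exponent in the last bracket is at least $r\beta_*/5-2i$. This is positive if $i=0$, and also if $i=1$ and $M\le M_0$. Thus $h|E\cap Q|^{1/2}\rho^{-2}\le L^{-5}$ for every $Q$.

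Summing \eqref{eq:sob} over the squares and using \eqref{eq:lower}, we find that the part of $\cB$ coming from $E$ is $\lesssim L^{-5}(\cD+\cB)$. Hence $\cB\lesssim L^{-5}(\cD+\mathcal M)$, and the bracket is non-positive.

\textbf{Step 4} (conclusion). By \eqref{eq:source}, $J_y(0)\lesssim h^{q+2}$. Also $h^\kappa\int_0^T\lambda\lesssim h^\kappa L\le1$. As long as $\max_yJ_y\le J_*$, \eqref{eq:ode} thus gives $J_y\lesssim L^{10}h^{q+2}$, which is less than $J_*/2$. By continuity the bound holds on $[0,T]$. H\"older's inequality on each square gives
\[
\int p^r\psi_+\lesssim h^{r-2/q}J_*^{1/q}\le L^{11}h^{1+r}.
\]
Finally $\partial_su\lesssim p^{\theta-1}\psi_+\lesssim p^r\psi_+$. Integrating over $s$ gives $p^1\preceq_hp^0$. \qed

\subsection{Proof of Proposition \ref{prop:change} (Changing the regularization)}\label{sec:change}

Let $h=h_n$ and $\ell=\epsilon_nL^3$, so that $\ell\le h^{K_0-1}$. We have $h^2\le p\le h^{-1}$, and every constant and power of $L$ is at most $h^{-1}$. The exponents $k_1,k_2,\dots$ below depend only on $\theta$, and not on $K_0$.

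\textbf{Step 1} (the path). Let $Y=X_{n'}-X_{n''}$ and $X=X_{n''}+sY$. Take $g$ and $p(0)$ from \eqref{eq:floor} with $d=h^{1+\kappa}$, and add $(1-s)ha^i$ to $g$. We must show $p^1\preceq_hp^0$. In terms of $v$, equation \eqref{eq:P} reads
\begin{equation}\label{eq:v}
\partial_tv=a\Delta v+|\nabla v|^2+2\nabla X\cdot\nabla v+\X+g .
\end{equation}
For a constant $\nu\in[0,\ell]$, the function $\psi=\partial_sv-\nu$ therefore solves \eqref{eq:lin} with $|\psi(0)|\le2\ell$ and
\[
S=S'-ha^i,\qquad S'=(Y+\nu)V+2\nabla Y\cdot\nabla v+\partial_s\X .
\]
Integrating \eqref{eq:P} over the torus gives
\[
\frac d{dt}\int p=\Big(1-\frac1\theta\Big)\int|\nabla p|^2+\frac1\theta\int\nabla p\cdot\nabla X-C+\int g .
\]
Since $g\ge-K$, this implies $\int_0^T\!\int|\nabla p|^2\lesssim L^4$. As $1<q\le2$, we have $\int_0^\ell(y-\nu)_+^{q-2}d\nu\lesssim\ell^{q-1}$ for every $y\in\R$. By Fubini's theorem we can choose $\nu$ such that
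\begin{equation}\label{eq:nu}
\int_0^T\!\!\int\psi_+^{q-2}(1+|\nabla p|^2)\lesssim L^4\ell^{q-2}.
\end{equation}

\textbf{Step 2} (the source). We use Proposition~\ref{prop:energy} with $X_f=0$ and $\omega=1$. Thus $G=p^m\psi_+^q$, and we put $J=\int G$. The function $\zeta=qp^m\psi_+^{q-1}$ belongs to $W^{1,1}$ for almost every $t$, by \eqref{eq:nu}. Write
\[
\int\zeta(Y+\nu)\Delta v=-\int(Y+\nu)\nabla\zeta\cdot\nabla v-\int\zeta\nabla Y\cdot\nabla v .
\]
Then \eqref{eq:compens} and Lemmas~\ref{lem:gauss}(c) and~\ref{lem:barrier} give
\[
\int\zeta S'\le\ell h^{-k_1}\int\Big[\psi_+^{q-2}|\nabla\psi|(1+|\nabla p|)+\psi_+^{q-1}\big(1+|\nabla p|^2+\lambda_\ell\big)\Big].
\]
On the other hand, $\cD\ge h^{k_2}\int(\psi_+^{q-2}|\nabla\psi|^2+\psi_+^q|\nabla p|^2)$. By \eqref{eq:gradG} and $|\nabla X|\le L^2$, the noise term in \eqref{eq:master} is at most $\frac{q-1}{64}\cD+KL^4\int G/p$. Also $mg+qp\,\partial_pg\le K$. With $F^2=Gp$, Young's inequality yields
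\begin{equation}\label{eq:ode2}
\dot J\le h^{-k_3}\mathcal R+\Big[h^{-k_3}\int F^2-\frac{q-1}{128}\cD-h^{k_3}\int\frac{F^2}\psi\Big],
\end{equation}
where
\[
\mathcal R=\int\big(\ell^2\psi_+^{q-2}+\ell^q\big)(1+|\nabla p|^2)+\ell(1+\lambda_\ell)\int\psi_+^{q-1}.
\]

\textbf{Step 3} (conclusion). Let $E=\{\psi>h^{2k_3+1}\}$. By Chebyshev's inequality, $|E|\le h^{-k_4}J$. By \eqref{eq:sob} on the whole torus,
\[
\int F^2\le h^{2k_3+1}\int\frac{F^2}\psi+K|E|^{1/2}\Big(\cD+\int F^2\Big).
\]
So there is $k_5$ such that, as long as $J\le h^{k_5}$, the bracket in \eqref{eq:ode2} is non-positive and $\|\psi_+\|_{L^q}\le h^2$. On such a time interval, \eqref{eq:nu} and $\int_0^T\lambda_\ell\lesssim L$ give $\int\mathcal R\,dt\lesssim L^4\ell$. Since $J(0)\lesssim\ell$, we get $J\le\ell h^{-k_3-1}$.

Now fix $K_0\geq k_3+k_5+3$. Then $J\le h^{k_5+1}$, and by continuity this holds on $[0,T]$. Finally $\partial_su\lesssim\psi_++2\ell$, which has $L^1$ norm $\lesssim h^2$. Integrating over $s$ gives $p^1\preceq_hp^0$. \qed

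\section{Continuity in time and proof of the main result}\label{sec:main}

\begin{lemma}\label{lem:time}
The pressure $p=p_n(\bb)$ satisfies $p\lesssim1$, and for $0<t'<t\le T$,
\begin{equation}\label{eq:time}
\|p^{\theta+1/2}(t)-p^{\theta+1/2}(t')\|_{L^2}^2\lesssim(t-t')/t' .
\end{equation}
Let $\phi$ be smooth. If $p_0=(X_n+\phi)_+$, then the left hand side of \eqref{eq:time} is at most $K_\phi(t-t')$, also for $t'=0$. If $X_\infty+\phi>0$, then $(p-X_n-\phi)_+$ is bounded in $L^2(0,T;H^1)$ as $n\to\infty$, for any $p_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:L1} and \eqref{eq:hto0}, it suffices to prove the bounds for $p=p_{n,h}(\bb)$, uniformly in $h$. The upper bound is Lemma~\ref{lem:barrier}. Multiplying \eqref{eq:v} by $p^{2\theta-1}$ gives
\begin{equation}\label{eq:energy}
p^{2\theta-1}\partial_tp=\tfrac1\theta\nabla\cdot(p^{2\theta}\nabla v)-p^{2\theta-1}\big(|\nabla v|^2-\X-g\big).
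\end{equation}
Here $p^{2\theta-1}|g|\lesssim1$, because $r<\theta-1$.

\textbf{Step 1} (the renormalized term). We claim that for $k\in\{2\theta-1,2\theta\}$,
\begin{equation}\label{eq:pairing}
\Big|\int p^k\X\Big|\lesssim1+\|p^{k/2}\nabla v\|_{L^2}.
\end{equation}
For $|y|\le1$, let $\tilde X$ be a mollification of $X$ at scale $|y|$. Lemma~\ref{lem:gauss}(d) gives $|\tilde X-X|\le K|y|^{9/10}$ and $|\nabla\tilde X|\lesssim|y|^{-1/10}$. The function $\tilde p=(v+\tilde X-K|y|^{9/10})_+$ then satisfies
\[
0\le p-\tilde p\lesssim|y|^{9/10},\qquad|\nabla\tilde p^k|\lesssim p^{k/2}|\nabla v|+|y|^{-1/10}.
\]
Hence $\|p^k(\cdot+y)-p^k\|_{L^2}\lesssim|y|^{9/10}(1+\|p^{k/2}\nabla v\|_{L^2})$. This bounds $p^k$ in $B^{9/10}_{2,\infty}\subset B^{1/10}_{1,1}$, and \eqref{eq:pairing} follows by duality with $\X\in C^{-1/10}$.

\textbf{Step 2} (energies). Integrating \eqref{eq:energy} and using \eqref{eq:pairing}, we get
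\[
\int_0^T\!\!\int p^{2\theta-1}|\nabla v|^2\lesssim1 .
\]
This proves the last claim, since $p>X_n+\phi$ on $\{v>\phi\}$. Multiplying \eqref{eq:energy} by $\partial_tp$ gives $\dot{\mathcal E}=-\int p^{2\theta-1}|\partial_tp|^2$ for
\[
\mathcal E=\frac1{2\theta}\int p^{2\theta}\big(|\nabla v|^2-\X\big)-\int\!\!\int_0^pw^{2\theta-1}g(w)\,dw .
\]
By \eqref{eq:pairing}, $\mathcal E\ge-K$ and $\int_0^T\mathcal E\lesssim1$. As $\mathcal E$ is non-increasing, $\mathcal E(t')\lesssim1/t'$, which gives \eqref{eq:time}.

If $p_0=w_+$ with $w=X_n+\phi$, we start $p_{n,h}$ instead from $d+\frac12(w+\sqrt{w^2+d^2})$. Then the convergence in \eqref{eq:hto0} still holds. As $h\to0$, the initial value of $\int p^{2\theta}|\nabla v|^2$ tends to $\int w_+^{2\theta}|\nabla\phi|^2$. So $\mathcal E(0)\le K_\phi$ for small $h$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
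Fix a reference approximating sequence, say the Fourier cutoffs at $\epsilon_n=2^{-n}$. For an integer $T$ put
\[
\mathcal F_n(\bb)=\int_0^T\!\!\int u_n(\bb),\qquad \mathcal F(\bb)=\limsup_{n\to\infty}\mathcal F_n(\bb).
\]
The function $\mathcal F$ is finite by Lemma~\ref{lem:time}. It is non-decreasing in $b_0$ and $b_1$, and it depends only on $(\hat\xi_k)_{k\ne0}$. Let $i=1$ if $M\le M_0$, and $i=0$ otherwise. Call $\bb$ \emph{regular} if $s\mapsto\mathcal F(\bb+s\ee_i)$ is continuous at $s=0$ for every $T$.

\textbf{Step 1} (regular parameters). Equation \eqref{eq:ren} corresponds to $\bb=(-c,\hat\xi_0)$. If $i=0$, let $\mathcal N$ be the union over $T$ of the sets of discontinuities of the monotone functions $c\mapsto\E\arctan\mathcal F(-c,\hat\xi_0)$. This set is at most countable, and for $c\notin\mathcal N$ the parameter $\bb$ is almost surely regular.

If $i=1$, fix any $c$ and condition on $(\hat\xi_k)_{k\ne0}$. Then $(-c,b_1)$ is regular for all but countably many $b_1$. The variable $\hat\xi_0$ is independent of the other modes and has a density. So $\bb$ is almost surely regular, and we take $\mathcal N=\emptyset$.

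\textbf{Step 2} (convergence in $L^1$). Let $\bb$ be regular. For $s>0$, Theorem~\ref{thm:comp} gives $\mathcal F(\bb-2s\ee_i)\le\liminf_n\mathcal F_n(\bb-s\ee_i)$. Therefore
\[
\Gamma_N:=\mathcal F_N(\bb+\eta_N\ee_i)-\mathcal F_N(\bb-\eta_N\ee_i)
\]
satisfies $\limsup_N\Gamma_N\le\mathcal F(\bb+s\ee_i)-\mathcal F(\bb-2s\ee_i)$ for all $s>0$. Hence $\Gamma_N\to0$.

Consider a second approximating sequence which agrees with the reference sequence at infinitely many indices. Let $\tilde u_n$ be its solutions with parameter $\bb$ and initial data $u_{0,n}\to u_0$ uniformly. Let $N$ be a large common index. Apply Theorem~\ref{thm:comp} to the second sequence with datum $u_{0,n}$, in both directions. It places $\tilde u_n$ between the solutions with index $N$ and parameters $\bb\pm\eta_N\ee_i$, up to errors $\eta_N$. By \eqref{eq:L1}, these two solutions converge to $u_N(\bb\pm\eta_N\ee_i)$ as $n\to\infty$. It follows that
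\[
\limsup_{n\to\infty}\|\tilde u_n-u_N(\bb)\|_{L^1((0,T)\times\T^2)}\le2T\eta_N+\Gamma_N .
\]
Taking $\tilde u_n=u_n(\bb)$ shows that $u_n(\bb)$ is a Cauchy sequence. Call its limit $u$. The same inequality then shows that every such sequence $\tilde u_n$ converges to $u$.

\textbf{Step 3} (uniformity in time). By \eqref{eq:time}, $\tilde u_n$ is equicontinuous in $L^1$ on $[t',T]$ for every $t'>0$. To treat $t=0$, let $\tau>0$. Since $p_0$ and $X_\infty$ are continuous, there are smooth $\phi^\pm$ with
\[
\|X_\infty+\phi^\pm-(p_0\pm2\tau)\|_\infty<\tau .
\]
For large $n$, the initial pressure of $\tilde u_n$ lies between $(X_n+\phi^-)_+$ and $(X_n+\phi^+)_+$, and these differ by at most $6\tau$. The comparison principle and the second claim of Lemma~\ref{lem:time} give
\[
\lim_{t'\to0}\limsup_{n\to\infty}\sup_{t\le t'}\|\tilde u_n(t)-u_0\|_{L^1}=0 .
\]
Together with Step~2 and the uniform bound, this proves $\tilde u_n\to u$ in $C([0,T];L^k)$ for $k<\infty$, and $u(0)=u_0$. The rest of (ii) follows from Lemma~\ref{lem:time} by weak compactness.

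\textbf{Step 4} (all regularizations). Take any $\m$ as in Assumption~\ref{ass:m}, and any sequence of values of $\epsilon$ tending to zero. A sparse subsequence can be completed to an approximating sequence by using the reference regularization, with datum $u_0$, at all remaining indices. Along this subsequence $u_\epsilon\to u$ almost surely, by Steps~1--3. This proves convergence in probability to a limit that does not depend on $\m$, which is (i).
\end{proof}

\appendix
\section{Auxiliary results: proof of Lemma \ref{lem:gauss}}

Recall that $\log(1/\epsilon_n)\lesssim L$. Summing over Fourier modes bounds the pointwise variances of the Gaussian fields, up to constants, as follows:
\[
\begin{array}{c|ccccc}
\text{field}&\nabla X,\ \nabla\Pi_\ell X&X-\Pi_\ell X&\Delta\Pi_\ell X&\nabla^2\Pi_\ell X&Y\\\hline
\text{variance}&L&\ell^2&\ell^{-2}&\epsilon_n^{-2}&\epsilon_n^2L
\end{array}
\]

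The function $\partial_s\X^s$ is affine in $s$, so we only need it at $s=0$ and $s=1$. The quadratic expressions in (b) and (c) are then multiples of functions
\[
f=\nabla X'\cdot\nabla X''-\E\,\nabla X'\cdot\nabla X'',
\]
where $X',X''$ arise from $X_\infty$ through multipliers $\m',\m''$. Both multipliers are $\lesssim(1+\epsilon_n|k|)^{-2}$. In addition $|\m'(k)|\lesssim\ell|k|(1+\epsilon_n|k|)^{-2}$, with $\ell=\ell_2$ for $X'=X_f$ and $\ell=\epsilon_n$ for $X'=Y$. By Wick's formula,
\[
\E|\hat f_k|^2\le2\sum_{k'+k''=k}\frac{\m'(k')^2\,\m''(k'')^2}{|k'|^2|k''|^2}\lesssim\frac{\ell^2L}{1+\epsilon_n|k|}.
\]
Distinct modes are uncorrelated by stationarity. So $\int f$ and $\nabla\Delta^{-1}f(x)$ have variance $\lesssim\ell^2L^2$.

A centred Gaussian variable exceeds $L^{2/3}$ standard deviations with probability smaller than any power of $h$. By hypercontractivity \cite{Jan97}, the same is true for an element of the second chaos and $L^{3/2}$ standard deviations. The expected sup norms of the gradients of all our fields are bounded by a fixed negative power of $h$. A union bound over a grid of polynomially small mesh therefore gives (a)--(c) with probability at least $1-h$. Since $\sum_n\sum_{h\le h_{n-1}}h<\infty$, they hold almost surely for all large $n$ and all $h$.

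For (d), take $h=h_n$, so that $L\lesssim n$. By (a), $\|\nabla Y\|_\infty\lesssim n^2$ and $\|\partial_s\X^s\|_\infty\lesssim n^4$. We use (c) and the interpolation inequalities
\[
\|Y\|_{C^{9/10}}\lesssim\|Y\|_\infty^{1/10}\|Y\|_{C^1}^{9/10},\qquad\|f\|_{C^{-1/10}}\lesssim\|f\|_{-1}^{1/10}\|f\|_\infty^{9/10}.
\]
They give $\|Y\|_{C^{9/10}}+\|\partial_s\X^s\|_{C^{-1/10}}\lesssim n^42^{-n/10}$, which is summable in $n$. The limit of $X_n$ is $X_\infty$, since the Fourier coefficients converge. \qed

\end{document}
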